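\documentclass[reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\1}{\mathbf 1}
\DeclareMathOperator{\dv}{div}
\allowdisplaybreaks

\begin{document}

\title[Fluctuations of the three-dimensional Coulomb plasma]{Gaussian fluctuations of the three-dimensional Coulomb plasma with Langevin dynamics}
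\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider point charges on the three-dimensional torus which repel through the Coulomb force, without cutoff, and are subject to friction and velocity noise. For independent initial data, we prove that the fluctuation processes converge in distribution to the Gaussian solution of the linearized Vlasov--Poisson--Fokker--Planck equation with conservative noise. The result holds on every time interval on which the mean field solution is regular, and it comes with an algebraic rate. The proof uses the martingale method and a relative entropy bound of order $o(\sqrt N)$ for a localized system.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

This paper concerns the fluctuations of $N$ charged particles on the torus $\T^3=\R^3/\mathbb Z^3$ which move according to
\begin{equation}\label{eq:particles}
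\dd X_i=V_i\dd t,\qquad
\dd V_i=\frac1N\sum_{j\ne i}K(X_i-X_j)\dd t-V_i\dd t+\sqrt2\dd B_i,\qquad t\in[0,T].
\end{equation}
This is the Langevin model of a plasma in contact with a heat bath. The force is $K=-\nabla g$, where $g$ is even and smooth on $\T^3\setminus\{0\}$ and
\begin{equation}\label{eq:g}
g(x)-\frac{\kappa}{|x|}\quad\text{extends smoothly across }x=0,\qquad\kappa>0 .
\end{equation}
The periodic Coulomb potential, which solves $-\Delta g=4\pi\kappa(\delta_0-1)$, is of this form. The $B_i$ are independent Brownian motions in $\R^3$. We write $Z_i=(X_i,V_i)\in\D:=\T^3\times\R^3$. The initial states $Z_i(0)$ are i.i.d.\ with density $f_0$ and independent of the $B_i$.

Our aim is to find the limit of the fluctuation process
\begin{equation}\label{eq:eta}
\eta^N_t:=\sqrt N\,(\mu_N(t)-f_t),\qquad \mu_N(t):=\frac1N\sum_{i=1}^N\delta_{Z_i(t)},
\end{equation}
where $f$ solves the Vlasov--Poisson--Fokker--Planck equation
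\begin{equation}\label{eq:vpfp}
\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=\dv_v(\nabla_vf+vf),\qquad E=K*\rho,\quad\rho=\int f\dd v .
\end{equation}

The convergence $\mu_N\to f$ is the mean field limit, and for the Coulomb force it is a recent result. Earlier derivations used a cutoff depending on $N$, see e.g.\ \cite{HLP20}. Bresch, Jabin and Soler \cite{BJS25} removed the cutoff in two dimensions for short times, by weighted $L^q$ estimates on the BBGKY hierarchy. The three-dimensional equation was derived by Feng and Wang \cite{FW26}. Quantitative propagation of chaos for unregularized repulsive Riesz forces is studied by Jiang and Wu \cite{JiW26a,JiW26b}. See also \cite{BDJ24,DJ26,NN26} for methods based on duality.

A central limit theorem requires more, namely that all nonlinear effects be $o(N^{-1/2})$. By It\^o's formula, $\eta^N$ solves the linearization of \eqref{eq:vpfp} up to a martingale and the quadratic term
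\begin{equation}\label{eq:quad}
\frac1{\sqrt N}\dv_v\big(\eta^N\,K*\eta^N\big),
\end{equation}
where self-interactions are omitted. For point vortices, Wang, Zhao and Zhu \cite{WZZ23} controlled the analogous term by the relative entropy and the Donsker--Varadhan formula. Shao and Zhao \cite{SZ25} treated vortices with a common noise, where the entropy bound is random, by combining this idea with a localization argument. We carry their strategy over to \eqref{eq:particles}. The new obstacle is that $|K(x)|\sim|x|^{-2}$ is far from locally square integrable, and that the singularity cannot be weakened by symmetrization, because test functions depend on the velocity. We prove nevertheless that \eqref{eq:quad} vanishes in the limit, so that $\eta^N$ converges to the solution of the fluctuation SPDE
\begin{equation}\label{eq:spde}
\dd\eta=\Big[-v\cdot\nabla_x\eta-E\cdot\nabla_v\eta-(K*\eta)\cdot\nabla_vf+\dv_v(\nabla_v\eta+v\eta)\Big]\dd t-\dv_v\big(\sqrt{2f}\dd W\big).
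\end{equation}
Here $W$ is an $\R^3$-valued space-time white noise, and $K*\eta$ is the field generated by the spatial marginal of $\eta$.

\begin{theorem}\label{thm:main}
Let $T>0$, let $f$ be a regular solution of \eqref{eq:vpfp} on $[0,T]$ in the sense of Definition \ref{def:regular}, and let $\eta$ be the Gaussian solution of \eqref{eq:spde} in the sense of Definition \ref{def:mild}. Then the fluctuation processes of the particle system \eqref{eq:particles} have the following properties.
\begin{enumerate}
\item For every sufficiently large $\alpha$, the process $\eta$ has a version in $C([0,T];\mathcal H^{-\alpha})$, and $\eta^N$ converges to $\eta$ in distribution in this space.
\item For all $\delta>0$, $t_1,\dots,t_n\in[0,T]$ and $\varphi_1,\dots,\varphi_n\in C_b^\infty(\D)$, there is a constant $C$ such that for all $N$,
\[
\Big|\E\exp\Big(\mathrm i\sum_{l=1}^n\eta^N_{t_l}(\varphi_l)\Big)-\E\exp\Big(\mathrm i\sum_{l=1}^n\eta_{t_l}(\varphi_l)\Big)\Big|\le CN^{-\frac1{20}+\delta}.
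\]
\end{enumerate}
\end{theorem}

The Hermite--Sobolev spaces $\mathcal H^{-\alpha}$ are defined in Section \ref{ssec:def}. Let $\rho_N$ be the spatial marginal of $\mu_N$. The choice $\varphi(y)=\int\vartheta(x)\cdot K(x-y)\dd x$ in part (2) gives the fluctuations of the electric field.

\begin{corollary}
For every smooth vector field $\vartheta$ on $\T^3$, the finite-dimensional distributions of $\sqrt N\int\vartheta\cdot(K*\rho_N(t)-E_t)\dd x$, $t\in[0,T]$, converge to those of the centered Gaussian process $\int\vartheta\cdot(K*\eta_t)\dd x$.
\end{corollary}

No smallness of $T$, of $\kappa$ or of the distance from equilibrium is required. The regularity of $f$ is a hypothesis, which we discuss in Remark \ref{rem:regular}. The proof needs both the repulsive sign and the noise, and the exponent $1/20$ is not expected to be optimal.

\subsection{Related literature}
For second order systems with smooth forces, the central limit theorem goes back to Braun and Hepp \cite{BH77}. It was refined by Lancellotti \cite{Lan09}, Duerinckx \cite{Due21}, and Bernou and Duerinckx \cite{BD24}. The martingale method in Hilbert spaces is due to Fernandez and M\'el\'eard \cite{FM97}.

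For singular first order systems, the results of \cite{WZZ23,SZ25} rest on the entropy estimates of Jabin and Wang \cite{JW16,JW18}. Gaussian fluctuations for overdamped gases with locally square integrable \emph{potentials} were obtained by Wang and Zhao \cite{WZ26} and by Delgadino, Gvalani and Rosenzweig \cite{DGR26}. This class contains the three-dimensional Coulomb potential. In the overdamped case the force only appears through $K(x-y)\cdot(\psi(x)-\psi(y))$, which is as singular as $g$. In \eqref{eq:particles} it appears through $K(x-y)\cdot(\psi(x,v)-\psi(y,w))$, which is as singular as $K$.

The closest results are those for singular second order systems. Duerinckx and Jabin \cite{DJ25} proved a central limit theorem for Langevin particles with square integrable \emph{forces}. Hao, Zhang and Zhao \cite{HZZ26} proved one for a class of singular kernels by transferring exponential moments from independent particles. Duerinckx and Jabin \cite{DJ26} then identified the fluctuations for a class that reaches the two-dimensional Coulomb force, which just fails to be square integrable. The three-dimensional Coulomb force does not even belong to $L^{3/2}$. To our knowledge, no central limit theorem was known for it, even for short times.

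\subsection{Outline of proof and difficulties}
Let $H_N$ be the relative entropy of the law of the particles with respect to $f^{\otimes N}$. In the approach of \cite{WZZ23,SZ25}, the term \eqref{eq:quad} has size $(H_N+1)/\sqrt N$. A bound $H_N=o(\sqrt N)$ should therefore suffice.

To look for such a bound, split the force at a length $r$. The long-range part contributes its squared $L^2$ norm, of order $1/r$, to the entropy. If the pair density is bounded, the short-range part contributes $N$ times its $L^1$ norm, that is $Nr$. Since $Nr+1/r\ge2\sqrt N$, this argument fails exactly at the three-dimensional Coulomb force. Moreover, no bound on the pair density is available to begin with, and the exponential moments of the long-range part are ruined by rare clusters of particles. We overcome these difficulties in three steps.

In the first step we localize. We truncate the smooth part of the force when it becomes much larger than the mean field. In the $L^q$ hierarchy of \cite{BJS25}, with Gibbs weights (compare \cite{FW26}), consecutive marginals are then coupled only by a short-range force of small norm. This gives bounds on all marginals on the whole of $[0,T]$.

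In the second step we use that two particles do not stay close for long. We invert the Kolmogorov operator of their relative motion and apply It\^o's formula to the resulting corrector. This is a two-body version of the It\^o--Tanaka trick \cite{FGP10,CdR17}. It replaces $Nr$ by almost $Nr^{11/9}$.

In the third step we write the long-range part as a martingale in the particle index, as in \cite{HR03,LLN20}, and stop it when a cluster appears. The choice $r\approx N^{-9/20}$ then gives $H_N\lesssim N^{9/20+\delta}$. The martingale method yields the limit, and the entropy bound shows that the truncation is never active, with high probability.

\subsubsection*{\bf Organization of the paper}
Section \ref{sec:prelim} contains the definitions, the entropy inequalities and the localized system. Section \ref{sec:uniform} carries out the three steps and proves tightness. Section \ref{sec:limit} identifies the limit and removes the localization.

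We use the following notation.
\begin{enumerate}
\item We write $z=(x,v)$, $\la v\ra=(1+|v|^2)^{1/2}$ and $M(v)=(2\pi)^{-3/2}e^{-|v|^2/2}$. On the torus, $|x|$ is the distance to $0$.
\item Both $\la\mu,\varphi\ra$ and $\mu(\varphi)$ denote the integral of $\varphi$ against $\mu$. The space $C_b^\infty(\D)$ consists of the functions whose derivatives of all orders are bounded.
\item We fix $\delta\in(0,1/20)$, which is no loss of generality, and take $N$ large. The relation $A\lesssim B$ means $A\le CB$, with $C$ depending only on $T$, $f$, $g$ and $\delta$.
\end{enumerate}

\section{Preliminaries}\label{sec:prelim}

\subsection{Definitions of solutions}\label{ssec:def}

\begin{definition}\label{def:regular}
A classical solution $f$ of \eqref{eq:vpfp} of mass one is \emph{regular} on $[0,T]$ if $h=f/M$ is bounded below by a positive constant, and $h$ and all its derivatives in $z$ are continuous and bounded on $[0,T]\times\D$.
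\end{definition}

For such a solution $\rho$ and $E$ are smooth. The equation shows that $\partial_th$ and its derivatives in $z$ are $O(\la v\ra)$.

\begin{remark}\label{rem:regular}
Suppose that $f_0/M\in C_b^\infty(\D)$ is bounded below by a positive constant, and that the potential $\phi=g*\rho$ is smooth on $[0,T]\times\T^3$. The function $\tilde h=e^{\phi}f/M$ solves
\[
\partial_t\tilde h=-v\cdot\nabla_x\tilde h-(E+v)\cdot\nabla_v\tilde h+\Delta_v\tilde h+(\partial_t\phi)\tilde h .
\]
The noise is additive and the drift has bounded derivatives. Hence the Feynman--Kac formula bounds $\tilde h$ from above and below, and bounds its derivatives. For such data, $f$ is therefore regular as long as its potential is smooth.
\end{remark}

The adjoint of the operator in brackets in \eqref{eq:spde} is
\[
\mathcal L_s\varphi=v\cdot\nabla_x\varphi+(E_s-v)\cdot\nabla_v\varphi+\Delta_v\varphi+\mathcal B_s\varphi,\qquad
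\mathcal B_s\varphi(y)=\int K(x-y)\cdot\nabla_v\varphi(z)\,f_s(z)\dd z .
\]

\begin{lemma}\label{lem:backward}
For $t\le T$ and $\varphi\in C_b^\infty(\D)$, the problem $\partial_s\varphi_s+\mathcal L_s\varphi_s=0$, $\varphi_t=\varphi$, has a unique solution $\varphi_s=P_{s,t}\varphi$, $s\in[0,t]$, with bounded derivatives in $z$. Moreover $\|P_{s,t}\varphi\|_{C^k}\le C_k\|\varphi\|_{C^k}$ for every $k$.
\end{lemma}

\begin{proof}
Let $T_{s,t}$ be the transition operators of the diffusion with generator $\mathcal L_s-\mathcal B_s$. Its stochastic flow has bounded derivatives, so $T_{s,t}$ is bounded on $C_b^k$. We have $K\in L^1$ and $\int\nabla_v\varphi\,f_s\dd v=-\int\varphi\nabla_vf_s\dd v$, so $\mathcal B_s$ is also bounded on $C_b^k$. The equation $\varphi_s=T_{s,t}\varphi+\int_s^tT_{s,u}\mathcal B_u\varphi_u\dd u$ is then uniquely solved by Picard iteration.
\end{proof}

\begin{definition}\label{def:mild}
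Let $\eta_0$ be a centered Gaussian field, independent of $W$, with $\E\,\eta_0(\varphi)^2=\la f_0,\varphi^2\ra-\la f_0,\varphi\ra^2$. The \emph{Gaussian solution} of \eqref{eq:spde} is its mild solution
\[
\eta_t(\varphi)=\eta_0(P_{0,t}\varphi)+\int_0^t\!\!\int_\D\sqrt{2f_s}\;\nabla_vP_{s,t}\varphi\cdot W(\mathrm ds,\mathrm dz),\qquad\varphi\in C_b^\infty(\D).
\]
\end{definition}

Let $(e_n)$ be a real orthonormal basis of eigenfunctions of $1-\Delta_x-\Delta_v+|v|^2$ on $\D$, with eigenvalues $\lambda_n$. The space $\mathcal H^{-\alpha}$ has the norm $\|\eta\|_{-\alpha}^2=\sum_n\lambda_n^{-\alpha}\eta(e_n)^2$. Put
\[
[\varphi]:=\max_{|\beta|\le5}\sup_z\la v\ra|\partial^\beta\varphi(z)|.
\]
The $e_n$ can be taken to be products of trigonometric and Hermite functions, so $[e_n]$ grows polynomially in $\lambda_n$. Throughout, $\alpha$ is so large that
\begin{equation}\label{eq:alpha}
\sum_n\lambda_n^{-\alpha/2}[e_n]<\infty .
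\end{equation}

\subsection{Relative entropy}
For probability measures $P\ll\nu$, let $H(P|\nu)=\int\log\frac{\mathrm dP}{\mathrm d\nu}\dd P$. The Donsker--Varadhan formula gives
\begin{equation}\label{eq:DV}
\E_PY\le H(P|\nu)+\log\E_\nu e^Y,\qquad Y\in L^1(P).
\end{equation}
In the next two lemmas $t$ is fixed, $\nu=f_t^{\otimes N}$, $P$ is a probability measure on $\D^N$, and $H=H(P|\nu)$.

\begin{lemma}\label{lem:linear}
For bounded $\varphi$ we have $\E_P\la\mu_N-f_t,\varphi\ra^2\lesssim\|\varphi\|_\infty^2(H+1)/N$. Moreover
\[
\E_P\|\rho_N-\rho_t\|^2_{H^{-3}(\T^3)}\lesssim(H+1)/N .
\]
\end{lemma}

\begin{proof}
If $\|\varphi\|_\infty\le1$, Hoeffding's inequality gives $\E_\nu\exp(N\la\mu_N-f_t,\varphi\ra^2/4)\le3$, and we apply \eqref{eq:DV}. The second bound follows by summing over Fourier modes.
\end{proof}

\begin{lemma}\label{lem:mart}
For $1\le i\le N$, let $w_i:\D\to\R$ and $a_i:\T^3\to[0,A]$ be functions which depend measurably on $Z_1,\dots,Z_{i-1}$ and satisfy $|w_i(z)|\le\la v\ra a_i(x)$. Then for $0<\lambda\le1$,
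\[
\E_P\Big|\sum_{i=1}^N\big(w_i(Z_i)-\la f_t,w_i\ra\big)\Big|\le\frac{H+1}\lambda+C_A\lambda\sum_{i=1}^N\E_P\|a_i\|_{L^2(\T^3)}^2 .
\]
\end{lemma}

\begin{proof}
Since $e^y\le1+y+y^2e^{|y|}$ and $f_t\lesssim M$,
\[
\la f_t,e^{\pm\lambda w_i}\ra\le1\pm\lambda\la f_t,w_i\ra+\lambda^2\int a_i^2\la v\ra^2e^{A\la v\ra}f_t\dd z
\le\exp\big(\pm\lambda\la f_t,w_i\ra+C_A\lambda^2\|a_i\|_2^2\big).
\]
Let $S$ be the sum inside the absolute value in the statement. Integrating out $Z_N,\dots,Z_1$ in turn, for each sign, gives $\E_\nu\exp(\lambda|S|-C_A\lambda^2\sum_i\|a_i\|_2^2)\le2$. Now apply \eqref{eq:DV}.
\end{proof}

\subsection{The localized particle system}\label{ssec:loc}
Fix a smooth, radial, nonincreasing function $\chi$ with $\chi=1$ on $\{|x|\le1/2\}$ and $\chi=0$ on $\{|x|\ge1\}$. For dyadic lengths $b'<b\le1/4$, define
\[
g_{<b}=\frac{\kappa\chi(x/b)}{|x|},\qquad g_{b',b}=g_{<b}-g_{<b'},\qquad g_b=g_{b/2,b}.
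\]
Let $K_{<b}$, $K_{b',b}$ and $K_b$ be the negative gradients of these functions, and let $K_{>b}=K-K_{<b}$. All these kernels are odd. The kernels $K_{>b}$ and $K_{b',b}$ are smooth, and
\begin{equation}\label{eq:kernels}
0\le g_{b',b}\le\frac\kappa{|x|},\qquad|K_{<b}|+|K_{b',b}|\lesssim\frac{\1_{|x|\le b}}{|x|^2},\qquad|K_{>b}|\lesssim\frac1{(|x|+b)^2}.
\end{equation}
Let $\eps$, $r_0$ and $r$ be dyadic numbers within a factor two of
\[
N^{-3},\qquad N^{-11/20},\qquad N^{-9/20},
\]
respectively. A fourth dyadic length $R$, independent of $N$, is chosen in Proposition \ref{prop:marginals}. We also fix the exponents
\[
a=\delta/2,\qquad 3-3/p=a,\qquad 1/p+1/q=1,
\]
so that $1<p<3/2$ and $q>3$.

\begin{lemma}\label{lem:collision}
The system \eqref{eq:particles} has a unique global strong solution, and
\[
\P\Big(\min_{t\le T}\min_{i\ne j}|X_i(t)-X_j(t)|\le\eps\Big)\lesssim N^{-1}.
\]
\end{lemma}

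\begin{proof}
Let $\mathcal E=\frac12\sum_i|V_i|^2+\frac1N\sum_{i<j}(g(X_i-X_j)-\inf g)$. Then $\E\,\mathcal E_0\lesssim N$. Before the first collision or explosion, the drift of $\mathcal E$ is $3N-\sum_i|V_i|^2$. Thus $\mathcal E_t+3N(T-t)$ is a nonnegative local supermartingale, and $\P(\sup_{t\le T}\mathcal E_t\ge A)\lesssim N/A$. This excludes collisions and explosion. If two particles are within distance $\eps$, then $\mathcal E\gtrsim1/(N\eps)$, and this event has probability $O(N^2\eps)$.
\end{proof}

Let $L=1+\sup_{t,b}\|K_{>b}*\rho_t\|_\infty$, which is finite by \eqref{eq:kernels}. Fix a smooth map $\Pi:\R^3\to\R^3$ with $|\Pi|\le2L$ and $\Pi(y)=y$ for $|y|\le L$. The \emph{localized system} is
\begin{equation}\label{eq:loc}
\dd X_i=V_i\dd t,\quad\dd V_i=(F_i-V_i)\dd t+\sqrt2\dd B_i,\quad
F_i=K_{\eps,R}*\rho_N(X_i)+\Pi\big(K_{>R}*\rho_N(X_i)\big).
\end{equation}
Equivalently, $F_i=K_{>\eps}*\rho_N(X_i)+D(X_i)$, where $D=\Pi(K_{>R}*\rho_N)-K_{>R}*\rho_N$. By the choice of $L$, the defect $D$ vanishes if $\|K_{>R}*(\rho_N-\rho_t)\|_\infty\le1$. Hence there are constants $c_R,C_R>0$ such that
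\begin{equation}\label{eq:D}
\|D_t\|_\infty\le C_R\,\1\big\{\|\rho_N(t)-\rho_t\|_{H^{-3}}>c_R\big\}.
\end{equation}

We also modify the initial law slightly. Put
\[
U_i=\frac1N\sum_{j\ne i}g_{\eps,R}(x_i-x_j),\qquad A_0=1+\kappa\|\rho_0\|_\infty\int_{\T^3}\frac{\mathrm dx}{|x|}.
\]
Choose a smooth function $\Upsilon\ge0$ with $\Upsilon=0$ on $[0,A_0]$ and $\Upsilon(u)\ge u-2A_0$. We start \eqref{eq:loc} from the probability density
\[
f_N(0)=\mathcal Z_N^{-1}\exp\Big(-\sum_i\Upsilon(U_i)\Big)f_0^{\otimes N},
\]
where $\mathcal Z_N$ is the normalizing constant. Let $f_N(t)$ be the density of the localized system. It is symmetric, and we denote its marginals by $f_{N,k}$. We compare them with the weights
\[
G_k=M^{\otimes k}\exp\Big(-\frac1N\sum_{i<j\le k}g_{\eps,R}(x_i-x_j)\Big).
\]

\begin{lemma}\label{lem:initial}
We have $\|f_N(0)-f_0^{\otimes N}\|_{L^1}\lesssim N^{-1/4}$ and $f_N(0)\le2f_0^{\otimes N}$. Moreover $f_{N,k}(0)\le C_1^kG_k$ for all $k\le N$, with $C_1$ independent of $R$ and $N$.
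\end{lemma}

\begin{proof}
Under $f_0^{\otimes N}$ and given $x_i$, the variable $U_i$ is a sum of independent terms, and its mean is at most $A_0-1$. Since $|x|^{-1}\in L^{5/2}$, the Marcinkiewicz--Zygmund inequality shows that $U_i>A_0$ has probability $O(N^{-5/4})$. So $\sum_i\Upsilon(U_i)=0$ outside an event of probability $O(N^{-1/4})$, which proves the first two claims. For the last one, use
\[
\frac1N\sum_{i<j\le k}g_{\eps,R}(x_i-x_j)-\sum_{i\le N}\Upsilon(U_i)\le\sum_{i\le k}(U_i-\Upsilon(U_i))\le2A_0k,
\]
and take $C_1=2e^{2A_0}\|f_0/M\|_\infty$.
\end{proof}

For fixed $N$, the forces $F_i$ are smooth functions of the positions alone. By the Feynman--Kac formula, $f_N/M^{\otimes N}$, its reciprocal and its derivatives grow at most exponentially in the velocities. This justifies all the integrations by parts below.

\emph{From now until Section \ref{ssec:removal}, the symbols $Z_i$, $\mu_N$, $\rho_N$ and $\eta^N$ refer to the localized system.} We set $H_N(t)=H(f_N(t)|f_t^{\otimes N})$.

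\section{Uniform estimates}\label{sec:uniform}

The main object of this section is the interaction term
\begin{equation}\label{eq:Q}
Q_t(\psi):=\big\la\mu_N(t)-f_t,\ \psi_t\cdot\big(K_{>\eps}*\rho_N(t)-K*\rho_t\big)\big\ra .
\end{equation}
Here $\psi:[0,T]\times\D\to\R^3$ is deterministic, continuous, $C^2$ in $z$ and piecewise $C^1$ in $t$. We measure it by
\[
\|\psi\|_*:=\sup_{t,z}\la v\ra^{-1}\big(|\psi|+|\nabla_z\psi|+|\Delta_v\psi|+|\partial_t\psi|\big).
\]
The term $Q$ governs both the entropy production and the nonlinearity \eqref{eq:quad}. We split it as $Q=Q^>+Q^<$, where
\begin{align}
Q^>(\psi)&=\la\mu_N-f,\ \psi\cdot K_{>r}*(\rho_N-\rho)\ra,\label{eq:Qlong}\\
Q^<(\psi)&=\la\mu_N,\psi\cdot K_{\eps,r}*\rho_N\ra-\la f,\psi\cdot K_{\eps,r}*\rho_N\ra-\la\mu_N-f,\psi\cdot K_{<r}*\rho\ra.\label{eq:Qshort}
\end{align}

\subsection{Estimates on the marginals}

\begin{proposition}\label{prop:marginals}
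There are $R>0$ and $C_0<\infty$, independent of $N$, such that for all $k\le N$, $t\le T$ and measurable $\Psi\ge0$,
\begin{equation}\label{eq:marginals}
\E\,\Psi(Z_1(t),\dots,Z_k(t))\le C_0^k\,\|\Psi\|_{L^p(M^{\otimes k}\mathrm dz)} .
\end{equation}
\end{proposition}

\begin{proof}
Integrating the Fokker--Planck equation of \eqref{eq:loc} gives
\[
\partial_tf_{N,k}+\mathcal T_kf_{N,k}+\sum_{i\le k}\dv_{v_i}J_i=\sum_{i\le k}\dv_{v_i}(\nabla_{v_i}f_{N,k}+v_if_{N,k}),
\]
where
\begin{align*}
\mathcal T_k&=\sum_{i\le k}\Big(v_i\cdot\nabla_{x_i}+\frac1N\sum_{j\le k}K_{\eps,R}(x_i-x_j)\cdot\nabla_{v_i}\Big),\\
J_i&=\int\Pi\big(K_{>R}*\rho_N(x_i)\big)f_N\dd z_{k+1}\cdots\mathrm dz_N+\frac{N-k}N\int K_{\eps,R}(x_i-x_{k+1})f_{N,k+1}\dd z_{k+1}.
\end{align*}
Put $h_k=f_{N,k}/G_k$ and $I_k=\int h_k^qG_k$, with the convention $I_{N+1}=0$. The vector field $\mathcal T_k$ is divergence free and $\mathcal T_kG_k=0$. The right side of the equation equals $\sum_i\dv_{v_i}(G_k\nabla_{v_i}h_k)$. Therefore
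\[
I_k'=q(q-1)\sum_{i\le k}\int h_k^{q-2}\big(\nabla_{v_i}h_k\cdot J_i-G_k|\nabla_{v_i}h_k|^2\big)
\le\frac{q^2}4\sum_{i\le k}\int h_k^{q-2}\Big|\frac{J_i}{G_k}\Big|^2G_k .
\]
We have $|J_i|/G_k\le2Lh_k+S_i$, where $S_i=0$ if $k=N$, and otherwise
\[
S_i=\int|K_{\eps,R}(x_i-x_{k+1})|\,h_{k+1}\frac{G_{k+1}}{G_k}\dd z_{k+1}.
\]
Since $g_{\eps,R}\ge0$, we have $G_{k+1}/G_k\le M(v_{k+1})$. H\"older's inequality in $z_{k+1}$ then gives
\[
\int S_i^qG_k\le\theta^qI_{k+1},\qquad\theta:=\|K_{\eps,R}\|_{L^p}\le CR^{1-a},
\]
with $C$ independent of $R$ and $N$. Using $h_k^{q-2}S_i^2\le h_k^q+S_i^q$, we obtain
\[
I_k'\le\Lambda k\,(I_k+\theta^qI_{k+1}),\qquad\Lambda:=\tfrac12q^2(4L^2+1).
\]

Let $y(t)=C_1^qe^{2\Lambda t}$. Neither $\Lambda$ nor $C_1$ depends on $R$, so we can fix $R$ so small that $\theta^qy(T)\le1$ for all $N$. Then $(y^k)'\ge\Lambda k(y^k+\theta^qy^{k+1})$ on $[0,T]$, and $I_k(0)\le y(0)^k$ by Lemma \ref{lem:initial}. Gronwall's lemma and downward induction from $k=N$ give $I_k\le y^k$. Finally, $G_k\le M^{\otimes k}$ yields
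\[
\int\Psi f_{N,k}\le I_k^{1/q}\|\Psi\|_{L^p(G_k)}\le y(T)^{k/q}\|\Psi\|_{L^p(M^{\otimes k})}.\qedhere
\]
\end{proof}

We keep this $R$ from now on. In particular, every moment of $V_i(t)$ is bounded uniformly in $N$ and $t$. When we use \eqref{eq:marginals}, we integrate first in the positions, with the velocities fixed. Polynomial factors in the velocities are then absorbed by the Maxwellians.

\subsection{Estimates on the short-range interaction}
In the absence of forces and friction, the relative state $(X_i-X_j,V_i-V_j)$ has the generator $\mathcal A=w\cdot\nabla_x+2\Delta_w$. Let $\Gamma_s$ be the periodized Gaussian density with covariance $\frac43s^3\,\mathrm{Id}$. We define the corrector
\[
u_b(x,w)=\int_0^1k_s(x,w)\dd s,\qquad k_s(x,w)=(\Gamma_s*K_b)(x+sw),
\]
and put $\bar u_b=|u_b|+|\nabla_wu_b|$.

\begin{lemma}\label{lem:corrector}
We have $\mathcal Au_b=k_1-K_b$ and $|k_1|\lesssim b^2$. For $1\le\ell\le\infty$ and $a_\ell=3-3/\ell$,
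\[
\sup_w\|u_b(\cdot,w)\|_{L^\ell}\lesssim b^{\frac53-a_\ell},\qquad\sup_w\|\bar u_b(\cdot,w)\|_{L^\ell}\lesssim b^{\frac43-a_\ell}.
\]
\end{lemma}

\begin{proof}
Since $\partial_s\Gamma_s=2s^2\Delta\Gamma_s$ and $\Delta_wk_s=s^2\Delta_xk_s$, we have $\partial_sk_s=\mathcal Ak_s$. This gives the identity. Next, $K_b=-\nabla g_b$, and $g_b(x)=b^{-1}\gamma(x/b)$ for a fixed $\gamma\in C_c^\infty(\R^3)$. By Young's inequality, for $j=0,1$ and $s\le1$,
\[
\|\nabla^j(\Gamma_s*K_b)\|_\ell\le\min\big(\|\nabla^{j+1}g_b\|_\ell,\ \|g_b\|_1\|\nabla^{j+1}\Gamma_s\|_\ell\big)\lesssim b^2\max(b,s^{3/2})^{-1-j-a_\ell}.
\]
The case $s=1$, $j=0$, $\ell=\infty$ bounds $k_1$. For the other two bounds, use $\nabla_wk_s=s\nabla_xk_s$ and
\[
\int_0^1s^j\max(b,s^{3/2})^{-1-j-a_\ell}\dd s\lesssim b^{\frac23(1+j)-1-j-a_\ell}.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:short}
We have $\displaystyle\E\sup_{t\le T}\Big|\int_0^tQ_s^<(\psi)\dd s\Big|\lesssim N^{-\frac{11}{20}+\delta}\|\psi\|_*$.
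\end{proposition}

\begin{proof}
Assume $\|\psi\|_*=1$. The functions $\rho$ and $\int\psi f\dd v$ are Lipschitz in $x$, and the kernels are odd. By \eqref{eq:kernels}, the last two terms of \eqref{eq:Qshort} are therefore $O(r^2)$ in $L^1(\P)$. In the first term we write
\[
K_{\eps,r}=K_{\eps,r_0}+\sum_{r_0<b\le r}K_b,
\]
where the sum is over dyadic $b$. By \eqref{eq:marginals}, the kernel $K_{\eps,r_0}$ contributes at most $C\|K_{\eps,r_0}\|_p\lesssim r_0^{1-a}$. It remains to estimate
\[
S_t:=\int_0^t\frac1{N^2}\sum_{i\ne j}K_b(X_i-X_j)\cdot\psi_s(Z_i)\dd s,\qquad r_0<b\le r .
\]

\emph{Step 1: It\^o's formula.} Let
\[
\Phi_t=\frac1{N^2}\sum_{i\ne j}u_b(X_i-X_j,V_i-V_j)\cdot\psi_t(Z_i).
\]
By Lemma \ref{lem:corrector},
\begin{equation}\label{eq:ito}
S_t=\Phi_0-\Phi_t+\int_0^te_s\dd s+\mathcal N_t,
\end{equation}
where $\mathcal N$ is a martingale and
\begin{align*}
e=\frac1{N^2}\sum_{i\ne j}\Big[&k_1\cdot\psi+\big((F_i-F_j-V_i+V_j)\cdot\nabla_w\big)u_b\cdot\psi+2\sum_{l=1}^3\partial_{w_l}u_b\cdot\partial_{v_l}\psi\\
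&+u_b\cdot\big(\partial_t+V_i\cdot\nabla_x+(F_i-V_i)\cdot\nabla_v+\Delta_v\big)\psi\Big].
\end{align*}
Here $u_b$ and $k_1$ are evaluated at $(X_i-X_j,V_i-V_j)$, and $\psi$ at $Z_i$. Write $\bar u_{ij}$ for the value of $\bar u_b$ at the same point. Then
\[
|e|\lesssim\frac1{N^2}\sum_{i\ne j}\la V_i\ra^2\la V_j\ra\big[b^2+\bar u_{ij}(1+|F_i|+|F_j|)\big],\qquad|F_i|\lesssim1+\frac1N\sum_{l\ne i}|X_i-X_l|^{-2}.
\]

\emph{Step 2: the error terms.} We apply \eqref{eq:marginals} with $k\le3$ and Lemma \ref{lem:corrector}. The terms with no singular force contribute $O(b^{4/3-a})$ to $\E|e_s|$. So do the terms with a force exerted by a third particle $l\notin\{i,j\}$, because $|x|^{-2}\in L^p$.

The force between $i$ and $j$ carries a factor $1/N$. Define $\ell$ by $3/\ell=1-2a$, so that $\frac1\ell+\frac{2+a}3=\frac1p$ and $a_\ell=2+2a$. H\"older's inequality gives
\[
\big\|\bar u_b(\cdot,w)|x|^{-2}\big\|_p\le\|\bar u_b(\cdot,w)\|_\ell\,\big\||x|^{-2}\big\|_{3/(2+a)}\lesssim b^{-\frac23-2a}.
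\]
Thus
\begin{equation}\label{eq:e}
\E|e_s|\lesssim b^{\frac43-a}+N^{-1}b^{-\frac23-2a},\qquad\E|\Phi_s|\lesssim b^{\frac53-a}.
\end{equation}

The martingale has the form $\mathcal N=N^{-2}\sum_i\int c_i\cdot\mathrm dB_i$, with
\[
|c_i|\lesssim\sum_{j\ne i}\big(\la V_i\ra\bar u_{ij}+\la V_j\ra\bar u_{ji}\big).
\]
We expand $|c_i|^2$ and use $a_{2p}=(3+a)/2$. By Doob's inequality,
\begin{equation}\label{eq:N}
\E\sup_{t\le T}\mathcal N_t^2\lesssim N^{-2}\sup_w\|\bar u_b\|_{2p}^2+N^{-1}\sup_w\|\bar u_b\|_p^2\lesssim N^{-2}b^{-\frac13-a}+N^{-1}b^{\frac83-2a}.
\end{equation}
The square root of this bound is dominated by the first bound in \eqref{eq:e}.

\emph{Step 3: the supremum in time.} In the square of the derivative $\dot S_t$, two pairs of indices are disjoint, share one index, or coincide. By \eqref{eq:marginals} with $k\le4$,
\[
\E\dot S_t^2\lesssim\|K_b\|_p^2+N^{-2}\|K_b\|_{2p}^2\lesssim b^{2-2a}+N^{-2}b^{-1-a}\lesssim b^{2-2a},
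\]
since $b\ge N^{-2/3}$. Every $t\in[0,T]$ lies in an interval $I\subset[0,T]$ of length $\tau=Tb^{4/9}$, and
\[
|S_t|\le\tau^{-1}\int_I|S_s|\dd s+\tau^{1/2}\|\dot S\|_{L^2(0,T)}.
\]
Inserting \eqref{eq:ito}, we get
\[
\sup_{t\le T}|S_t|\le|\Phi_0|+\frac1\tau\int_0^T|\Phi_s|\dd s+\int_0^T|e_s|\dd s+\sup_{t\le T}|\mathcal N_t|+\tau^{1/2}\|\dot S\|_{L^2(0,T)}.
\]
With \eqref{eq:e} and \eqref{eq:N}, this gives
\[
\E\sup_{t\le T}|S_t|\lesssim b^{\frac{11}9-a}+N^{-1}b^{-\frac23-2a}.
\]
After summing over dyadic $b$, the total is at most a constant times
\[
r^2+r_0^{1-a}+r^{\frac{11}9-a}+N^{-1}r_0^{-\frac23-2a}\lesssim N^{-\frac{11}{20}+\delta}.\qedhere
\]
\end{proof}

\subsection{Estimates on the relative entropy}
We first exclude dense clusters. Let $\omega(x)=(|x|+r)^{-2}$, so that $|K_{>r}|\lesssim\omega$, $\|\omega\|_p\lesssim1$ and $\|\omega\|_2^2\lesssim1/r$. At a fixed time $t$, consider the decreasing events
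\[
\mathcal G_n=\Big\{\sup_x\frac1N\sum_{j\le n}\omega(x-X_j)\la V_j\ra\le A_1\Big\},\qquad0\le n\le N .
\]

\begin{lemma}\label{lem:good}
There is a constant $A_1$ such that $\P(\mathcal G_N^c)\lesssim N^{-10}$, uniformly in $t\le T$.
\end{lemma}

\begin{proof}
By \eqref{eq:marginals}, the event $\max_j\la V_j\ra>\log N$ has probability $O(N^{-10})$. Outside this event, each of the numbers $y_j=N^{-1}\omega(x-X_j)\la V_j\ra$ is at most $\log N/(Nr^2)\lesssim N^{-1/10}\log N$.

Let $k=\lceil(\log N)^2\rceil$, $A\ge1$, and fix $x$. If $\sum_jy_j>A$, the sum still exceeds $A/2$ after any $k$ terms are removed. Hence
\[
\sum_{j_1,\dots,j_k\text{ distinct}}y_{j_1}\cdots y_{j_k}\ge(A/2)^k .
\]
By \eqref{eq:marginals}, the left side has expectation at most $(C_0\|\omega\la v\ra\|_{L^p(M)})^k$. So for a sufficiently large constant $A$, this inequality holds with probability at most $2^{-k}$. We take a union bound over an $r$-net of $\T^3$ with $O(r^{-3})$ points. Since $\omega(x-y)\le4\omega(x'-y)$ when $|x-x'|\le r$, the lemma holds with $A_1=4A$.
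\end{proof}

\begin{proposition}\label{prop:long}
For all $t\le T$ we have $N\,\E|Q^>_t(\psi)|\lesssim\big(H_N(t)+r^{-1}\big)\|\psi\|_*$.
\end{proposition}

\begin{proof}
Assume $\|\psi\|_*=1$ and omit $t$. For $z\in\D$, define $\xi(z)\in L^2(\T^3;\R^3\times\R)$ by
\[
\xi(z)(y)=\big(K_{>r}(y-x),\ K_{>r}(x-y)\cdot\psi(z)\big).
\]
Put $\bar\xi=\xi-\int\xi f\dd z$ and $\Xi_n=(\Xi'_n,\Xi''_n)=N^{-1}\sum_{j\le n}\bar\xi(Z_j)$. Since $|\xi(z)(y)|\lesssim\la v\ra\omega(y-x)$,
\begin{equation}\label{eq:xi}
\|\bar\xi(z)\|_2^2\lesssim\la v\ra^2/r,\qquad\|\Xi_n\|_\infty\lesssim1\quad\text{on }\mathcal G_n .
\end{equation}
Both $N\|\Xi_n\|_2^2$ and $N|Q^>|$ are bounded by $Cr^{-2}\sum_j\la V_j\ra^2$. By Lemma \ref{lem:good} and the Cauchy--Schwarz inequality, the event $\mathcal G_N^c$ contributes $O(1)$ to their expectations.

\emph{Step 1: the field $\Xi_n$.} Let $\sigma=\max_{n\le N}\E\|\Xi_n\|_2^2$, which is finite. We have
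\[
N\|\Xi_n\|_2^2=2\sum_{i\le n}\big(\Xi_{i-1},\bar\xi(Z_i)\big)_{L^2}+\frac1N\sum_{i\le n}\|\bar\xi(Z_i)\|_2^2 .
\]
On $\mathcal G_N$, the first sum equals $\sum_{i\le n}(w_i(Z_i)-\la f,w_i\ra)$, where $w_i(z)=\1_{\mathcal G_{i-1}}(\Xi_{i-1},\xi(z))_{L^2}$. We apply Lemma \ref{lem:mart} with $a_i=C\1_{\mathcal G_{i-1}}\,\omega*|\Xi_{i-1}|$. These functions are uniformly bounded by \eqref{eq:xi}, and $\|a_i\|_2\lesssim\|\Xi_{i-1}\|_2$. Taking the maximum over $n$, we find
\[
N\sigma\le\frac{2(H_N+1)}\lambda+C\lambda N\sigma+\frac Cr .
\]
For a small constant $\lambda$, this gives $N\sigma\lesssim H_N+1/r$.

\emph{Step 2: the quadratic term.} Let $\mathsf k(z,z')=K_{>r}(x-x')\cdot\psi(z)$. Let $\bar{\mathsf k}$ be obtained from $\mathsf k$ by centering with respect to $f$ in each variable. Then
\[
NQ^>=\frac1N\sum_{i,j}\bar{\mathsf k}(Z_i,Z_j).
\]
Since $K_{>r}(0)=0$, we have $|\bar{\mathsf k}(z,z)|\lesssim\la v\ra$. So the diagonal contributes $O(1)$ to $N\E|Q^>|$. We group the other terms by their larger index. On $\mathcal G_N$, their sum is
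\[
\sum_{i\le N}\big(w_i(Z_i)-\la f,w_i\ra\big),\qquad w_i(z)=\1_{\mathcal G_{i-1}}\big(\psi(z)\cdot\Xi'_{i-1}(x)+\Xi''_{i-1}(x)\big).
\]
Lemma \ref{lem:mart}, with $a_i=2\,\1_{\mathcal G_{i-1}}|\Xi_{i-1}|$ and $\lambda=1$, gives $N\E|Q^>|\lesssim H_N+1+N\sigma$. Step 1 completes the proof.
\end{proof}

We can now close the entropy estimate.

\begin{theorem}\label{thm:entropy}
The localized system satisfies
\[
\sup_{t\le T}H_N(t)\lesssim N^{\frac9{20}+\delta},\qquad
\E\sup_{t\le T}\Big|\int_0^tQ_s(\psi)\dd s\Big|\lesssim N^{-\frac{11}{20}+\delta}\|\psi\|_* .
\]
\end{theorem}

\begin{proof}
Let $\ell_i=\nabla_{v_i}\log(f_N/f^{\otimes N})$. The equations for $f_N$ and $f^{\otimes N}$ differ only in the force, so
\[
H_N'=\sum_i\E\big[(F_i-E(X_i))\cdot\ell_i-|\ell_i|^2\big].
\]
Write $F_i-E(X_i)=D(X_i)+\mathsf b(X_i)$, with $\mathsf b=K_{>\eps}*\rho_N-K*\rho$. First,
\[
D(X_i)\cdot\ell_i-|\ell_i|^2\le\|D\|_\infty^2/4.
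\]
Next, $\mathsf b(x_i)$ does not depend on the velocities, so $\int\mathsf b(x_i)\cdot\nabla_{v_i}f_N=0$. For the same reason $\la f,\psi\cdot\mathsf b\ra=0$, where $\psi:=\nabla_v\log f$. Consequently
\[
\sum_i\E[\mathsf b(X_i)\cdot\ell_i]=-N\,\E\la\mu_N,\psi\cdot\mathsf b\ra=-N\,\E\,Q(\psi).
\]
Since $\psi=-v+\nabla_v\log h$, Definition \ref{def:regular} gives $\|\psi\|_*\lesssim1$. By \eqref{eq:D} and Lemma \ref{lem:linear},
\begin{equation}\label{eq:Dbound}
\E\|D_t\|_\infty+\E\|D_t\|_\infty^2\lesssim(H_N(t)+1)/N .
\end{equation}
Also $H_N(0)\le\log2$ by Lemma \ref{lem:initial}. Propositions \ref{prop:short} and \ref{prop:long} now yield
\[
H_N(t)\lesssim N^{\frac9{20}+\delta}+\int_0^t\big(H_N(s)+r^{-1}\big)\dd s .
\]
Since $r^{-1}\lesssim N^{9/20}$, Gronwall's lemma proves the first bound. The second follows from the first and the same two propositions.
\end{proof}

\subsection{Tightness}
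Let $\varphi_s$ be a deterministic test function with bounded derivatives in $z$, and let $\psi=\nabla_v\varphi$. The force terms in the equations for $\mu_N$ and $f$ satisfy
\[
\la\mu_N,\psi\cdot K_{>\eps}*\rho_N\ra-\la f,\psi\cdot E\ra
=\la\mu_N-f,\psi\cdot E+\mathcal B\varphi\ra+Q(\psi)-\la f,\psi\cdot K_{<\eps}*\rho_N\ra .
\]
It\^o's formula therefore gives
\begin{equation}\label{eq:etaN}
\eta^N_t(\varphi_t)=\eta^N_0(\varphi_0)+\int_0^t\eta^N_s\big((\partial_s+\mathcal L_s)\varphi_s\big)\dd s+\mathcal M^N_t(\varphi)+\mathcal R^N_t(\varphi),
\end{equation}
where
\begin{align*}
\mathcal M^N_t(\varphi)&=\sqrt{\frac2N}\sum_i\int_0^t\psi_s(Z_i)\cdot\mathrm dB_i,\\
\mathcal R^N_t(\varphi)&=\sqrt N\int_0^t\Big[Q_s(\psi)+\la\mu_N,\psi\cdot D\ra-\la f,\psi\cdot K_{<\eps}*\rho_N\ra\Big]\dd s .
\end{align*}
Set $\gamma=\frac1{20}-\delta>0$. Theorem \ref{thm:entropy}, \eqref{eq:Dbound} and $\|K_{<\eps}\|_1\lesssim\eps$ imply
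\begin{equation}\label{eq:R}
\E\sup_{t\le T}|\mathcal R_t^N(\varphi)|\lesssim N^{-\gamma}\big(\|\psi\|_*+\|\psi\|_\infty\big).
\end{equation}

\begin{lemma}\label{lem:mild}
For $t\le T$ and $\varphi\in C_b^\infty(\D)$, let
\[
\hat\eta^N_t(\varphi)=\eta_0^N(P_{0,t}\varphi)+\mathcal M^N_t(P_{\cdot,t}\varphi).
\]
Then $\E\,\hat\eta^N_t(\varphi)^2\lesssim\|\varphi\|_{C^3}^2$ and $\E|\eta^N_t(\varphi)-\hat\eta^N_t(\varphi)|\lesssim N^{-\gamma}\|\varphi\|_{C^3}$.
\end{lemma}

\begin{proof}
The first bound follows from $f_N(0)\le2f_0^{\otimes N}$, It\^o's isometry and Lemma \ref{lem:backward}. For the second, use \eqref{eq:etaN} with $\varphi_s=P_{s\wedge t,t}\varphi$. By Lemma \ref{lem:backward} and the identity $\partial_s\psi_s=-\nabla_v\mathcal L_s\varphi_s$ for $s<t$, we have $\|\psi\|_*+\|\psi\|_\infty\lesssim\|\varphi\|_{C^3}$. So \eqref{eq:R} applies.
\end{proof}

\begin{lemma}\label{lem:tight}
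The laws of $\eta^N$ are tight in $C([0,T];\mathcal H^{-\alpha})$.
\end{lemma}

\begin{proof}
Let $\varphi$ be a Schwartz function which does not depend on time. Then $\mathcal L_s\varphi\in C_b^\infty(\D)$ and $\|\mathcal L_s\varphi\|_{C^3}\lesssim[\varphi]$. Define
\[
Y_t=\eta_0^N(\varphi)+\int_0^t\hat\eta^N_s(\mathcal L_s\varphi)\dd s+\mathcal M_t^N(\varphi).
\]
By \eqref{eq:etaN}, \eqref{eq:R} and Lemma \ref{lem:mild},
\[
\E\sup_{t\le T}|\eta^N_t(\varphi)-Y_t|\lesssim N^{-\gamma}[\varphi].
\]
The integrand in $Y$ has second moment $O([\varphi]^2)$, and the quadratic variation of $\mathcal M^N(\varphi)$ has derivative at most $2\|\nabla_v\varphi\|_\infty^2$. The Cauchy--Schwarz inequality, the Burkholder--Davis--Gundy inequality and Kolmogorov's criterion give $\E\|Y\|_{C^{1/4}([0,T])}\lesssim[\varphi]$.

Hence the processes $\eta^N(\varphi)$ are tight in $C([0,T])$, and $\E\sup_t|\eta^N_t(\varphi)|\lesssim[\varphi]$. Taking $\varphi=e_n$, we get
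\[
\E\sup_{t\le T}\Big(\sum_{n>m}\lambda_n^{-\alpha}\eta_t^N(e_n)^2\Big)^{1/2}\lesssim\sum_{n>m}\lambda_n^{-\alpha/2}[e_n].
\]
By \eqref{eq:alpha}, this tends to zero as $m\to\infty$, uniformly in $N$. Together with the tightness of each coordinate, this proves the lemma.
\end{proof}

\section{Convergence to the fluctuation SPDE}\label{sec:limit}

\subsection{Identification of the limiting points}

\begin{proposition}\label{prop:fdd}
The estimate in Theorem \ref{thm:main}(2) holds for the localized system.
\end{proposition}

\begin{proof}
Here the constants may also depend on the test functions. Let
\[
\varphi_s=\sum_l\1_{s\le t_l}P_{s,t_l}\varphi_l,\qquad s_0^2=\la f_0,\varphi_0^2\ra-\la f_0,\varphi_0\ra^2,\qquad s_1^2=2\int_0^T\la f_s,|\nabla_v\varphi_s|^2\ra\dd s .
\]
By Definition \ref{def:mild}, the variable $\sum_l\eta_{t_l}(\varphi_l)$ is centered Gaussian with variance $s_0^2+s_1^2$. By Lemma \ref{lem:mild},
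\[
\E\Big|\sum_l\eta^N_{t_l}(\varphi_l)-\eta_0^N(\varphi_0)-\mathcal M^N_T(\varphi)\Big|\lesssim N^{-\gamma}.
\]
The quadratic variation $\mathcal V=2\int_0^T\la\mu_N(s),|\nabla_v\varphi_s|^2\ra\dd s$ of $\mathcal M^N(\varphi)$ is bounded by a deterministic constant. The complex exponential martingale is therefore a true martingale, and
\[
\E\exp\big(\mathrm i\eta^N_0(\varphi_0)+\mathrm i\mathcal M^N_T(\varphi)+\mathcal V/2\big)=\E\exp\big(\mathrm i\eta_0^N(\varphi_0)\big).
\]
Lemma \ref{lem:linear} and Theorem \ref{thm:entropy} give $\E|\mathcal V-s_1^2|\lesssim N^{-\frac{11}{40}+\frac\delta2}\le N^{-1/4}$. Thus
\[
\E\exp\big(\mathrm i\eta^N_0(\varphi_0)+\mathrm i\mathcal M^N_T(\varphi)\big)=e^{-s_1^2/2}\,\E\exp\big(\mathrm i\eta_0^N(\varphi_0)\big)+O(N^{-1/4}).
\]
Under $f_0^{\otimes N}$, the variable $\eta_0^N(\varphi_0)$ is a normalized sum of bounded, centered i.i.d.\ variables. Its characteristic function at $1$ is $e^{-s_0^2/2}+O(N^{-1/2})$. By Lemma \ref{lem:initial}, passing to $f_N(0)$ changes this value by $O(N^{-1/4})$.
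\end{proof}

\subsection{Removal of the localization}\label{ssec:removal}

\begin{lemma}\label{lem:coupling}
The systems \eqref{eq:particles} and \eqref{eq:loc} can be coupled so that they coincide on $[0,T]$ with probability at least $1-CN^{-1/4}$.
\end{lemma}

\begin{proof}
For the localized system, let $\zeta_t=\rho_N(t)-\rho_t$. Since $\nabla\delta_x\in H^{-3}(\T^3)$, we have
\[
\|\partial_t\zeta_t\|_{H^{-3}}\lesssim1+\frac1N\sum_i|V_i(t)|,
\]
and the right side has bounded second moment. Lemma \ref{lem:linear} and Theorem \ref{thm:entropy} then give
\[
\E\sup_{t\le T}\|\zeta_t\|^2_{H^{-3}}\le\E\|\zeta_0\|_{H^{-3}}^2+2\int_0^T\E\big[\|\zeta_t\|_{H^{-3}}\|\partial_t\zeta_t\|_{H^{-3}}\big]\dd t\lesssim N^{-\frac{11}{40}+\frac\delta2}\le N^{-1/4}.
\]
By \eqref{eq:D}, the defect $D$ vanishes on all of $[0,T]$ outside an event of probability $O(N^{-1/4})$.

We drive both systems by the same Brownian motions. By Lemma \ref{lem:initial}, we can couple their initial states so that they differ with probability $O(N^{-1/4})$. By Lemma \ref{lem:collision}, the particles of \eqref{eq:particles} stay at mutual distances greater than $\eps$, outside an event of probability $O(N^{-1})$. At such distances $K=K_{>\eps}$. Outside these three events, both systems solve the equation with the smooth force $K_{>\eps}*\rho_N$, with the same initial data and the same additive noise. Hence they coincide.
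\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:coupling}, the laws of the fluctuation processes of \eqref{eq:particles} and \eqref{eq:loc} are within $O(N^{-1/4})$ in total variation. Part (2) therefore follows from Proposition \ref{prop:fdd}.

By Lemma \ref{lem:tight}, the laws for the localized system are tight in $C([0,T];\mathcal H^{-\alpha})$. By Proposition \ref{prop:fdd}, under every limiting point the coordinates $\eta_t(e_n)$ have the joint Gaussian distributions of Definition \ref{def:mild}. These distributions determine a law on $C([0,T];\mathcal H^{-\alpha})$. So the limiting point is unique, and it is the law of a continuous version of $\eta$. Lemma \ref{lem:coupling} transfers the convergence to \eqref{eq:particles}, which proves part (1).
\end{proof}

\end{document}
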